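\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Delbar}{\overline{\Delta}}
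\newcommand{\cXbar}{\overline{\mathcal{X}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lord}{lord}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov compactness in higher dimensions]{Gromov compactness for higher-dimensional stable maps to K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volumes of stable maps from $n$-dimensional semi-log canonical pairs to a compact K\"ahler space satisfy the descending chain condition, and that the stable maps of a given volume form a compact Hausdorff space. This extends Gromov's compactness theorem for holomorphic curves to domains of any dimension. It also extends the boundedness theorem of Hacon--M\textsuperscript{c}Kernan--Xu and the compactness of KSBA moduli to domains and targets that need not be algebraic. As part of the proof, we establish stable reduction for analytic families with non-normal general fiber, locally over a base of any dimension.
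\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Stable maps}
By Gromov's theorem~\cite{Gro85}, holomorphic curves of bounded genus and area in a compact K\"ahler manifold $W$ subconverge to maps from nodal curves. For subvarieties of higher dimension and bounded volume there is a compact space of cycles~\cite{Fuj78,Lie78}. A limit cycle, however, may be non-reduced or arbitrarily singular, and it forgets the components contracted by the map.

Alexeev~\cite{Ale96} proposed the right limits: maps $f\colon(X,\Delta)\to W$ from \emph{semi-log canonical} (\emph{slc}) pairs such that $K_X+\Delta$ is ample over $W$. When $W$ is projective, so is $X$, and these \emph{stable maps} have compact moduli by the theory of Koll\'ar--Shepherd-Barron--Alexeev (KSBA) stable pairs~\cite{HMX18,KP17,DR19,Kol23}.

\subsection{The K\"ahler setting and main results}
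For a K\"ahler target, $X$ may carry no big line bundle, but $f$ is still a projective morphism. The minimal model program for such morphisms has been developed by Fujino and Enokizono--Hashizume~\cite{Fno22,EH25}, and in the slc case by Landi~\cite{Lan26}. We prove the compactness theorem that belongs to this setting.

\begin{definition}\label{def:stable}
Let $W$ be a compact complex space. A \emph{stable map} is a projective morphism $f\colon(X,\Delta)\to W$ from an slc pair of pure dimension $n\geq1$ such that $K_X+\Delta$ is $f$-ample. We call it \emph{normal} if $X$ is normal and connected.

A \emph{stable family} over a complex manifold $S$ is a proper morphism $(\cX,\Delta)\to W\times S$, flat over $S$, such that $K_\cX+\Delta$ is $\QQ$-Cartier and every fiber over $S$ is a stable map. As usual, this includes the condition that $\Supp\Delta$ contains no irreducible component of a fiber or of its conductor.
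\end{definition}

Now let $\omega$ be a K\"ahler class on $W$. The areas of curves in $W$ are bounded away from zero, so after rescaling $\omega$ we may and do assume that
\begin{equation}\label{eq:large}
\omega\cdot C\geq 4n\qquad\text{for every rational curve }C\subset W.
\end{equation}
The \emph{volume} of a stable map is
\[
\vol(f):=(K_X+\Delta+f^*\omega)^n .
\]
For a connected curve of genus $g$ with $k$ marked points, it is $2g-2+k$ plus the area.

Let $\Mbar_{n,N,v}(W,\omega)$ be the set of isomorphism classes of stable maps of dimension $n$ and volume $v$ such that $N\Delta$ is integral. We give it the finest topology for which every stable family of such maps induces a continuous map from its base.

\begin{theorem}\label{thm:main}
Fix positive integers $n$ and $N$, and a compact K\"ahler space $(W,\omega)$ satisfying~\eqref{eq:large}.
\begin{enumerate}
\item The set of $v\in\RR$ for which $\Mbar_{n,N,v}(W,\omega)$ is nonempty satisfies the descending chain condition (DCC).
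\item For every $v$ there are a stable family over a complex manifold $S$ and a compact subset $K\subset S$ such that the fibers over $K$ are, up to isomorphism, exactly the elements of $\Mbar_{n,N,v}(W,\omega)$.
\item The space $\Mbar_{n,N,v}(W,\omega)$ is compact and Hausdorff.
\end{enumerate}
\end{theorem}

The volume has to be fixed, because volumes of stable surfaces accumulate already when $W$ is a point. For domains with milder singularities an upper bound is enough, as in Gromov's theorem.

\begin{corollary}\label{cor:gromov}
In the setting of Theorem~\ref{thm:main}, fix $\epsilon>0$. Let $f_i\colon(X_i,\Delta_i)\to W$ be normal stable maps of dimension $n$ and bounded volume, with $N\Delta_i$ integral and all log discrepancies at least $\epsilon$. For instance, the $X_i$ may be manifolds and $\Delta_i=0$. Then a subsequence of $(f_i)$ consists of the fibers of one stable family over a convergent sequence of points of its base.
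\end{corollary}

Theorem~\ref{thm:main} concerns the moduli space as a topological space. We do not construct a complex structure on it, or a moduli stack over non-reduced bases.

\subsection{Stable reduction for analytic slc families}
An slc pair is determined by its \emph{normalization data} $(\Xbar,\Dbar,\Delbar,\tau)$. Here $\Dbar$ is the conductor on the normalization $\Xbar$, and $\tau$ is the gluing involution of the normalization $\Dbar^\nu$ of $\Dbar$.

Let $T^0$ be a dense Zariski-open subset of a complex manifold $T$. We call a stable family over $T^0$ \emph{meromorphic on $T$} if its normalization, with its boundary, extends to a space projective over $W\times T$ in such a way that $\tau$ extends bimeromorphically. This holds whenever the family itself has a projective extension.

\begin{theorem}\label{thm:reduction}
Let $W$ be a compact complex space, and consider a stable family over $T^0$ that is meromorphic on $T$. For every compact $K\subset T$ there are a complex manifold $S$, a generically \'etale holomorphic map $q\colon S\to T$, and a compact $K'\subset S$ with $q(K')=K$, such that the pullback of the family to $q^{-1}(T^0)$ extends to a stable family over $S$.
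\end{theorem}

For a disk, this is the existence part of the valuative criterion of properness. An approach to that case, through semi-stable reduction for non-normal families, is announced in~\cite[\S1.2]{Lan26}. The same section points out that Koll\'ar's gluing theory is missing in the analytic category. We deduce the case we need from the algebraic theory in Proposition~\ref{prop:gluing}.

\subsection{The algebraic case}
If $W$ is projective and $\omega$ is rational, Theorem~\ref{thm:main} follows from the theory of stable pairs, by adding general hyperplane sections to $\Delta$; see~\cite{Ale96} and~\cite[Theorem~5.6]{DR19}. Two tools of that theory are unavailable here.

The first is effective birationality, which embeds birational models of all the pairs in one projective space. Instead, we map the general fibers of $f$ to a KSBA moduli space and bound the height of the resulting moduli map. The Khovanskii--Teissier inequalities then present $X$ as a cover of bounded degree, with bounded branch locus, of a bounded cycle in a fixed K\"ahler space. The height estimate uses the principle that the stable model has least height (cf.~\cite{WX14}) and the ampleness of the CM line bundle~\cite{PX17}. From there we follow the strategy of~\cite{HMX13,HMX18}.

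The second is weak semistable reduction~\cite{AK00}, whose proof uses projectivity over the base. We keep its combinatorial step. We replace the rest by Cutkosky's local monomialization~\cite{Cut17}, which is enough because log canonicity is an integrability condition.

We rely on two results from recent preprints: the existence of good minimal models~\cite{Ope26,HJL26} and the K\"ahler cone theorem in the form of~\cite[Theorem~1.3]{HX26}. They enter through Theorem~\ref{thm:lcmodel} and Lemma~\ref{lem:nef}.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we state the results we quote and prove some lemmas on volumes and families. Gluing is treated in \S\ref{sec:gluing}, and Theorem~\ref{thm:reduction} is proved in \S\ref{sec:reduction}. In \S\ref{sec:bounded} we prove boundedness for normal stable maps. Theorem~\ref{thm:main} and Corollary~\ref{cor:gromov} follow in \S\ref{sec:proofs}.

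\subsection{Conventions and Notation}
Complex spaces are Hausdorff and second-countable, and manifolds may have components of different dimensions. Boundaries have rational coefficients. Resolutions are projective, and we shrink non-compact spaces around the relevant compact sets when taking them. \emph{General} means outside a nowhere dense analytic subset.

We write $A_{X,\Delta}(E)$ for the log discrepancy. A \emph{log center} is the center of a divisor $E$ with $A_{X,\Delta}(E)<1$. We use the same symbol for a class and its pullbacks.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cycles on K\"ahler spaces}
In a compact K\"ahler space, the volumes of $d$-dimensional subvarieties are bounded away from zero. The cycles of bounded volume lie in a compact analytic subspace of the Barlet space, and every irreducible analytic subset of that subspace is resolved by a compact K\"ahler manifold~\cite{Fuj78,Fuj82,Lie78,Var89}.

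\begin{remark}[Noetherian induction]\label{rmk:induction}
Consider finitely many spaces and coherent sheaves, proper over an irreducible base. By generic flatness and Sard's theorem, resolutions, normalizations, images, differents and direct images commute with restriction to general fibers. So a property such as being the graph of an isomorphism of pairs holds for the general fiber once it holds for a Zariski-dense set of fibers.

Suppose we want to place the objects indexed by a subset $\Lambda$ of a compact complex space in finitely many families. It is enough to consider an irreducible analytic subset $T$ in which $\Lambda\cap T$ is Zariski-dense, and to treat the points of $\Lambda$ in some dense Zariski-open subset of $T$. In doing so we may replace $T$ by a compact manifold mapping onto it.
\end{remark}

Applying this to a resolution of the universal cycle gives the following.

\begin{lemma}\label{lem:resolution}
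The $d$-dimensional subvarieties $Z$ of bounded volume in a compact K\"ahler space $(W,\omega)$ have resolutions $Y\to Z$, isomorphic over $Z_{\mathrm{reg}}$, such that $K_Y\cdot\omega^{d-1}$ takes finitely many values.\qed
\end{lemma}

Let $\xi,\zeta$ be nef classes on a connected compact K\"ahler $n$-fold, and let $\Omega$ be a product of $n-k$ nef classes. The Khovanskii--Teissier inequalities~\cite{Gro90} give
\begin{equation}\label{eq:KT}
(\xi^k\Omega)\,(\zeta^k\Omega)^{k-1}\leq(\xi\,\zeta^{k-1}\Omega)^k .
\end{equation}

\subsection{Log canonical models and volumes}
The \emph{log order} of a meromorphic $m$-canonical form $\eta$ along a divisor $E$ is $\lord_E\eta:=\ord_E\eta+m$. Under a finite cover it is multiplied by the ramification index. We call $\eta$ \emph{logarithmic} if its log orders along all divisors on all resolutions are non-negative.

For a normal pair $(X,\Delta)$, the form $\eta$ is a section of $m(K_X+\Delta)$ if and only if $\lord_E\eta\geq mA_{X,\Delta}(E)$ for all prime divisors $E$ on $X$. The same inequality then holds for all divisors over $X$. Thus the relative log canonical algebras $R(X/W,K_X+\Delta)$ of bimeromorphic pairs can be compared inside the algebra of meromorphic forms. We always do so in sufficiently divisible degrees.

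\begin{theorem}\label{thm:lcmodel}
Let $(Y,B)\to V$ be a projective morphism of complex spaces, with $(Y,B)$ lc and $K_Y+B$ big on the general fibers of each component of $Y$ over its image. Then $(Y,B)$ has a log canonical model over $V$.
\end{theorem}

Indeed, projective lc pairs with pseudo-effective log canonical divisor have good minimal models~\cite{Ope26}, \cite[Theorem~1.1]{HJL26}. By~\cite[Theorem~1.7]{EH25} the same then holds for $(Y,B)$ locally over $V$, and log canonical models patch. The klt case is due to Fujino~\cite{Fno22}.

\begin{lemma}\label{lem:nef}
Assume~\eqref{eq:large}. Let $f\colon(X,\Delta)\to W$ be a normal stable map of dimension $n$, and set $L=K_X+\Delta$. Then $L+\frac12\omega$ is nef and $L+\omega$ is K\"ahler.
\end{lemma}
\begin{proof}
The class $L+s\omega$ is K\"ahler for $s\gg0$, so the second claim follows from the first.

Take a log resolution $\widetilde X\to X$, and let $\widetilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then $K_{\widetilde X}+\widetilde\Delta=L+E$ with $E\geq0$ exceptional. Choose a rational $0<\epsilon<1$ smaller than the nonzero coefficients of $E$, and let $(Y,(1-\epsilon)\Delta_Y)$ be the log canonical model of $(\widetilde X,(1-\epsilon)\widetilde\Delta)$ over $X$. The divisor $E_Y-\epsilon\Delta_Y$ is ample over $X$, so the negativity lemma gives $E_Y\leq\epsilon\Delta_Y$, and hence $E_Y=0$. Therefore $K_Y+\Delta_Y=L$, the divisor $\Delta_Y$ is $\QQ$-Cartier, and $(Y,(1-\delta)\Delta_Y)$ is klt for $0<\delta\leq\epsilon$.

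Let $\kappa$ be a K\"ahler class on $Y$. Choose $\delta$ so that $\kappa+\delta\Delta_Y$ is K\"ahler, and put $D=K_Y+(1-\delta)\Delta_Y$. The cone theorem~\cite[Theorem~1.3]{HX26} says that the dual of the nef cone of $Y$ is generated by its $D$-non-negative part and by rational curves $\Gamma$ with $D\cdot\Gamma\geq-2n$. Consider
\[
L+\tfrac12\omega+\kappa=D+\tfrac12\omega+(\kappa+\delta\Delta_Y).
\]
The right side is non-negative on the $D$-non-negative part, and by~\eqref{eq:large} on the curves $\Gamma$ not contracted in $W$. The left side is positive on the contracted ones. So this class is nef, and we let $\kappa\to0$.
\end{proof}

\begin{lemma}\label{lem:compare}
Assume~\eqref{eq:large}. Let $f,f'$ be normal stable maps of dimension $n$, bimeromorphic over $W$, with log canonical classes $L,L'$. If $R(X/W,L)\subset R(X'/W,L')$, then $\vol(f)\leq\vol(f')$. Equality holds only if $f\simeq f'$.
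\end{lemma}
\begin{proof}
Since $L$ is relatively semi-ample, $G=L'-L$ is an effective divisor on a common resolution. With $\alpha=L+\omega$ and $\alpha'=L'+\omega$, we have
\[
\vol(f')-\vol(f)=\sum_{j=0}^{n-1}G\cdot\alpha^j\alpha'^{\,n-1-j},
\]
and every term is non-negative. If the sum vanishes, then $G\cdot\alpha^{n-1}=0$, so $G$ is exceptional over $X$. It is also nef over $X$, so $G=0$. Then the two pairs have the same log discrepancies and the same log canonical algebra.
\end{proof}

\subsection{Stable pairs and stable families}
We quote the following facts on projective pairs.

\begin{theorem}\label{thm:KSBA}
Fix $e\geq1$ and a finite set $I\subset[0,1]\cap\QQ$. Consider projective lc pairs $(F,B)$ of dimension $e$, with coefficients in $I$ and $K_F+B$ big.
\begin{enumerate}
\item There is an $m$ such that $|m(K_F+B)|$ is always birational. In particular, the volumes are bounded away from zero.
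\item There is a rational $\epsilon>0$ such that $K_F+(1-\epsilon)B$ is big whenever $(F,B)$ is log smooth.
\item Fix $\epsilon,c>0$, and consider only the pairs with $K_F+B$ ample of volume at most $c$ and with log discrepancies at least $\epsilon$. There are an integer $k$ and a family of stable pairs $u\colon(U,\Delta_U)\to M$ over a normal projective scheme, such that each of these pairs has at least one and at most $k$ isomorphisms onto fibers of $u$. Moreover, $L_U=K_{U/M}+\Delta_U$ is nef, and the CM class $\lambda=u_*(L_U^{e+1})$ is ample.
\end{enumerate}
\end{theorem}

For (1) and (2), see~\cite[Theorem~1.3 and \S7]{HMX14}. The pairs in (3) are bounded by~\cite[Theorem~3.1]{HMX13} and~\cite[Theorem~1.6]{HMX14}, and have finitely many volumes. One takes for $M$ a finite cover of their moduli stacks~\cite[\S6]{KP17}. The positivity statements are in~\cite{PX17}.

\begin{lemma}\label{lem:locstable}
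Let $p\colon(\cX,\Delta)\to S$ be a stable family.
\begin{enumerate}
\item The pair $(\cX,\Delta+p^*H)$ is slc for every reduced simple normal crossing (snc) divisor $H$ on an open subset of $S$.
\item An isomorphism onto another stable family over a dense Zariski-open subset of $S$ extends over $S$, provided it is bimeromorphic on the normalizations.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $\cX$ is $S_2$ by flatness, and it is nodal in codimension one. Complete $H$ to the divisor of a coordinate system centered at a given point $s$. Starting from the fiber over $s$, add one coordinate at a time and apply inversion of adjunction~\cite{Fno24} on the normalization, as in~\cite[\S2.1]{Kol23}.

(2) Suppose the center of a divisor $E$ maps onto a nowhere dense subset $S_E$ of $S$. Near a general point of $S_E$, choose a smooth hypersurface $H\supset S_E$. By (1), the log discrepancy of $E$ is at least $\ord_Ep^*H\geq1$. So all log centers dominate components of $S$.

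Now we use~\cite[Theorem~2.23]{Lan26}, the analytic form of~\cite[Theorem~11.40]{Kol23}. It says that a bimeromorphic map of lc pairs with relatively ample log canonical divisors is an isomorphism, if it is one outside the preimage of a closed subset of the base over which neither pair has a log center. Thus the normalization data are isomorphic, and so are the families.
\end{proof}

\section{Gluing}\label{sec:gluing}

We realize analytic normalization data, locally on the base, as a transversal slice of algebraic data. Approximation has long been used to algebraize analytic germs; for a recent instance in the minimal model program, see~\cite[Proposition~4.2]{HW26}. First we show that slices remain slc.

\begin{lemma}\label{lem:slice}
Let $(\cX,\Delta)$ be an algebraic slc pair. Let $z_1,\dots,z_k$ be holomorphic functions on an open subset of $\cX^{\mathrm{an}}$ on which $(\cX,\Delta+\sum\dv z_i)$ is slc. Then the $z_i$ form a regular sequence along their common zero space $X$, and $(X,\Delta|_X)$ is slc.
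\end{lemma}
\begin{proof}
We start with a depth estimate. Suppose $g_1,\dots,g_q$ are holomorphic germs vanishing at $x$, and $(\cX,\Delta+\sum\dv g_i)$ is slc at $x$. Then $(\cX,\Delta,\mathfrak m_x^q)$ is slc at $x$. By Bertini's theorem, we may replace the $g_i$ by general algebraic functions in $\mathfrak m_x$. In the algebraic category, a Cartier divisor in the reduced boundary of an slc pair is again slc, in particular $S_2$~\cite[\S2.1]{Kol23}. Applying this $q$ times gives
\begin{equation}\label{eq:depth}
\depth_x\cX\geq\min\{q+2,\dim\cX\}.
\end{equation}

Put $X_j=\{z_1=\dots=z_j=0\}$, and assume inductively that $(X_{j-1},\Delta+\sum_{i\geq j}\dv z_i)$ is slc. By adjunction and the classification of slc surface germs, $X_j$ is a reduced Cartier divisor in $X_{j-1}$ and is nodal in codimension one. Moreover, the rest of the boundary restricts to it and gives an lc pair on its normalization. It remains to prove that $X_j$ is $S_2$.

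If it is not, there is an irreducible germ $C\subset X_j$ of dimension $c\leq\dim X_j-2$ along which $\depth_xX_j\leq c+1$. Choose functions $\ell_1,\dots,\ell_c$ that are independent on $C$, and a point $x\in C$ whose image under $(\ell_1,\dots,\ell_c)$ is a regular value on all strata of a log resolution. Then~\eqref{eq:depth} applies to $z_1,\dots,z_j$ together with the functions $\ell_i-\ell_i(x)$. It gives $\depth_xX_j=\depth_x\cX-j\geq c+2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:gluing}
Let $(\Xbar,\Dbar+\Delbar)$ be an lc pair, projective over a complex space $V$, with $\Dbar$ reduced and $K_{\Xbar}+\Dbar+\Delbar$ ample over $V$. Let $\tau$ be an involution of $(\Dbar^\nu,\Diff_{\Dbar^\nu}\Delbar)$ over $V$ that is not the identity on any component.
\begin{enumerate}
\item These are the normalization data of an slc pair $(X,\Delta)$, proper over $V$, with $K_X+\Delta$ ample over $V$.
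\item Let $t_1,\dots,t_r$ be holomorphic functions on $V$ such that $(\Xbar,\Dbar+\Delbar+\sum\dv t_i)$ is lc. Then they form a regular sequence on $X$ along their common zero space $X_0$, and $(X_0,\Delta|_{X_0})$ is slc.
\end{enumerate}
\end{proposition}
\begin{proof}
A pair is determined by its normalization data, so the statement is local on $V$. We may take $V$ to be the germ of $\CC^m$ at $0$, with coordinates $w$. By relative GAGA, projective spaces over this germ, with their morphisms and coherent sheaves, come from projective schemes over $A=\CC\{w\}$.

\emph{Step 1: algebraic models.} By Popescu's theorem~\cite{Pop86}, $A$ is a filtered colimit of smooth $\CC[w]$-algebras $A'$. Any finite diagram of projective $A$-schemes and coherent sheaves descends to $P=\Spec A'$ for large $A'$. We call the result a \emph{model}. The homomorphism $A'\to A$ defines a holomorphic section of $P\to\CC^m$. It identifies $V$ with the germ, at a point $o$, of a submanifold $\{z_1=\dots=z_k=0\}$ of $P^{\mathrm{an}}$.

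We can choose the model of a given $Y\subset\PP^M_A$ so that $z=(z_1,\dots,z_k)$ is a regular sequence on it at all points over $o$. To do so, resolve $\cO_Y$ by a finite complex of sums of sheaves $\cO(j)$, starting with $\cO$, and descend the complex. Modulo $z$ it is exact in positive degrees. By the local flatness criterion, its cokernel is flat over the $z$-space at the points over $o$.

So each model is a flat deformation of the original object. After shrinking $P$ around $o$ in the Zariski topology, it inherits reducedness, normality, smoothness and the snc property, and its dimension is larger by $k$. A morphism of models is finite, or a local isomorphism, near every point where the original one is.

\emph{Step 2: the models are normalization data.} Take a log resolution $\pi\colon Y\to\Xbar$ on which the strict transform $D_Y$ of $\Dbar$ is smooth, and write
\[
\pi^*(K_{\Xbar}+\Dbar+\Delbar)=K_Y+\sum b_jE_j,\qquad \dv(\pi^*t_i)=\sum m_{ij}E_j,
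\]
with $\sum E_j$ snc. Then $b_j+\sum_im_{ij}\leq1$, and the different is the pushforward of $(\sum b_jE_j-D_Y)|_{D_Y}$ to $\Dbar^\nu$. Let $\mathcal L=\cO(\ell(K_{\Xbar}+\Dbar+\Delbar))$ be invertible, with all $\ell b_j$ integers.

Apply Step~1 to $\Xbar$, $\Dbar$, $\Dbar^\nu$, $Y$, the $E_j$, the components of the $E_j\cap D_Y$, and their images in $\Xbar$ and $\Dbar^\nu$. Descend all the morphisms among them, including $\tau$ and its action on the components of the different. Descend also $\mathcal L$, the isomorphism $\pi^*\mathcal L\simeq\cO_Y(\ell(K_Y+\sum b_jE_j))$, and the $t_i$ with their divisors. This makes sense for $\omega_Y$, since it is a twist of the determinant of the normal bundle in $\PP^M$, which commutes with slicing by $z$.

By Step~1, the model of $\pi$ is a log resolution of a normal scheme, and the model of $\Dbar^\nu$ is the normalization of the model of $\Dbar$. Each divisor in our list is contracted exactly when the original one is. The divisor $K_Y+\sum b_jE_j$ is still relatively $\QQ$-linearly trivial, so it is the pullback of its pushforward. Hence the model of $(\Xbar,\Dbar+\Delbar)$ is lc, with the same crepant coefficients $b_j$, and its log canonical divisor is ample over $P$. Its different has the same coefficients as before, so it is invariant under the model of $\tau$.

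\emph{Step 3: gluing and slicing.} Koll\'ar's gluing theorem in its relative form (\cite[Theorem~5.13]{Kol13}, \cite[Theorem~11.38]{Kol23}) is statement (1) for schemes of finite type over $\CC$. It yields an algebraic slc pair $(\cX,\Delta_\cX)$ over $P$ with these normalization data. On the model of $Y$, the $z_i$ are coordinates transversal to the snc divisor. So $(\cX,\Delta_\cX+\sum\dv z_i+\sum\dv t_i)$ is slc near the fiber over $o$.

By Lemma~\ref{lem:slice}, the slice $X=\{z=0\}\subset\cX$ is slc and satisfies (2). The finite surjection $\Xbar\to X$ is an isomorphism away from $\Dbar$, and it identifies general points of $\Dbar$ according to $\tau$. Thus $X$ has the prescribed normalization data.
\end{proof}

\section{Stable reduction}\label{sec:reduction}

A \emph{local blow-up} of a manifold is the blow-up of an open subset along a nowhere dense smooth center. We use the following form of Cutkosky's theorem.

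\begin{theorem}[{\cite[\S1]{Cut17}}]\label{thm:cutkosky}
Let $Y\to T$ be a generically submersive map of complex manifolds, $B\subset Y$ a divisor, and $Q\subset Y$ a compact set. There are finitely many holomorphic maps $Y_j\to T_j$ lying over $Y\to T$, and compact sets $Q_j\subset Y_j$, with the following properties.
\begin{enumerate}
\item The maps $Y_j\to Y$ and $T_j\to T$ are compositions of local blow-ups.
\item In suitable coordinates, $Y_j\to T_j$ is given by monomials whose exponent matrix has full rank, and the preimage of $B$ lies in the coordinate hyperplanes.
\item The images of the $Q_j$ cover a neighborhood of $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $(\cXbar,\cD,\Delbar,\tau)$ be the extended normalization data. By Lemma~\ref{lem:locstable}(2) we may shrink $T^0$. So we assume that $\cXbar$ and $\cD^\nu$ are flat with normal fibers over $T^0$, and that a log resolution $\cY\to\cXbar$ restricts to a log resolution of each of these fibers. Let $\cB$ be the horizontal part of the sum of the strict transform of $\cD+\Delbar$ and the reduced exceptional divisor.

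Fix an ultrafilter $\cU$ on $K$, with limit $t$. We will repeatedly change the base by shrinking it around the limit point, or by a proper surjective generically finite map from a manifold. Each time we lift the ultrafilter, and by properness the lift converges. We write $S$ for the current base. It is enough to extend the family over one such $S$. Indeed, a compact neighborhood of the limit point in $S$ has image in $T$ whose trace on $K$ belongs to $\cU$. Since $\cU$ is arbitrary, finitely many of these images cover $K$.

\emph{Step 1: monomial charts.} Apply Theorem~\ref{thm:cutkosky} to $\cY\to T$, the divisor $\cB$, and the fiber over $t$. After shrinking $S$, every point of $\cY$ over the image of $S$ comes from some $Q_j$. Let $C_j\subset T_j$ be the image of $Q_j$. We can arrange that for each $j$ either
\begin{enumerate}
\item[(a)] $S\to T$ factors through $T_j$, or
\item[(b)] for almost every point of $S$, its image in $T$ is not in the image of $C_j$.
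\end{enumerate}
To see this, go up the tower of local blow-ups from $T$ to $T_j$. Suppose $S$ maps to some stage. If the limit point maps outside the image of $C_j$ in that stage, shrink $S$. This gives (b), because almost every point of $T$ has at most one preimage in that stage. Otherwise the limit point maps into the open set that is blown up next, and we shrink $S$ and principalize the pullback of the center.

Next, arrange that $S$ is a polydisk with a divisor $\Sigma=\{t_1\cdots t_r=0\}$ that contains the preimage of $T\smallsetminus T^0$ and, in case (a), the preimages of the coordinate hyperplanes of $T_j$. All these properties survive further base changes, with $\Sigma$ replaced by its preimage.

\emph{Step 2: reduced fibers over $\Sigma$.} Let $p\colon\cY'\to S$ be a log resolution of the closure of $\cY\times_T(S\smallsetminus\Sigma)$ in $\cY\times_TS$, isomorphic over $S\smallsetminus\Sigma$. Let $\cB'$ be the closure of the pullback of $\cB$. Each $t_i$ is locally a unit times a monomial in the components of the snc divisor $p^{-1}(\Sigma)$. This defines a map from the finite cone complex of $p^{-1}(\Sigma)$ to $\RR^r_{\geq0}$.

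As in~\cite{AK00}, choose a smooth subdivision of $\RR^r_{\geq0}$ in which the image of every cone is a union of cones. Change the base by this toric modification and pass to a chart. Replace $\cY'$ by its normalized main pullback. Its cones are the intersections of the old cones with preimages of the new ones, so every ray now maps onto a ray. In other words, exactly one $t_i$ vanishes along each component of $p^{-1}(\Sigma)$. Now extract $M$-th roots of the $t_i$, with $M$ divisible by all the vanishing orders, and normalize again. Then $p^*\Sigma$ is reduced.

Both base changes are log \'etale, so they are crepant for the boundary $\cB'+p^{-1}(\Sigma)$. Therefore $(\cY',\cB'+p^*\Sigma)$ is lc. Let $(\cX^c,\cB^c)$ be the log canonical model of $(\cY',\cB')$ over $W\times S$. Over $S\smallsetminus\Sigma$ it is the pullback of $(\cXbar,\cD+\Delbar)$.

\emph{Step 3: log canonicity.} Let $s\in S$, and let $H=\Sigma+\dv h$ be the divisor of a coordinate system centered at $s$. We claim that $(\cX^c,\cB^c+p^*H)$ is lc near each point $x$ over $s$.

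Choose a section $\eta$ of $m(K_{\cX^c}+\cB^c+p^*\Sigma)$, defined over a neighborhood of the image of $x$ in $W\times S$, that does not vanish at $x$. We work over this neighborhood. The claim says that $\eta/h^m$ is logarithmic. Note that $\eta$ is also a section of $m(K_{\cY'}+\cB'+p^*\Sigma)$.

Let $\cY''$ be a log resolution of $(\cY',\cB'+p^*H)$, and let $\rho$ be the norm of a section defining the resulting snc divisor. Then $\eta/h^m$ is logarithmic if and only if the measure
\[
\mu_\epsilon=\rho^{\epsilon}\,|\eta/h^m|^{2/m}
\]
is locally finite for all $\epsilon>0$.

For $j$ as in (a), let $Y_j'$ be the normalized main part of $Y_j\times_{T_j}S$. It is log smooth over $(S,\Sigma)$, so its toroidal boundary together with $\dv h$ is again a reduced toroidal boundary. The pullback of $\eta$ along the meromorphic map $Y_j'\dashrightarrow\cY'$ is logarithmic, and it has poles only along the toroidal boundary. Hence $\eta/h^m$ is logarithmic on $Y_j'$. It follows that the pullback of $\mu_\epsilon$ is locally finite on a resolution $Y_j''$ of $Y_j'$ that maps to $\cY''$.

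By Step~1, almost every point of a compact subset of $\cY''$ is the image of a point of some $Y_j''$ lying over $Q_j$. These preimages lie in compact sets. So $\mu_\epsilon$ is locally finite, which proves the claim.

\emph{Step 4: gluing.} Write $\cB^c=\cD^c+\Delta^c$ for the closures of the pullbacks of $\cD$ and $\Delbar$. By adjunction, $((\cD^c)^\nu,\Diff\Delta^c+p^*\Sigma)$ is lc. As $p^*\Sigma$ is Cartier, $((\cD^c)^\nu,\Diff\Delta^c)$ has no log center over $\Sigma$. By~\cite[Theorem~2.23]{Lan26}, $\tau$ extends to an involution of this pair.

Glue by Proposition~\ref{prop:gluing}(1). By Step~3 and Proposition~\ref{prop:gluing}(2), the result is flat over $S$ with slc fibers. It is the required stable family.
\end{proof}

\section{Boundedness of normal stable maps}\label{sec:bounded}

In this section we fix $(W,\omega)$, $n$ and $N$ as in Theorem~\ref{thm:main}. We consider normal stable maps of dimension $n$ with $N\Delta$ integral.

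\begin{definition}
A \emph{log smooth family} consists of a connected compact K\"ahler manifold $T$, a dense Zariski-open subset $T^0$, and a reduced snc pair $(\cZ,\cB)$ projective over $W\times T$, such that $\cZ$ and all strata of $\cB$ are smooth with connected fibers over $T^0$.

The family \emph{carries} $f\colon(X,\Delta)\to W$ if for some $t\in T^0$ there is a bimeromorphic map $Z_t\dashrightarrow X$ over $W$ that takes every prime divisor not in $B_t$ to a prime divisor of $X$ not in $\Supp\Delta$.
\end{definition}

\subsection{Bimeromorphic boundedness}

\begin{theorem}\label{thm:birbounded}
For every $v$, the normal stable maps of volume at most $v$ are carried by finitely many log smooth families.
\end{theorem}
\begin{proof}
We write $c$ and $C$ for positive constants that depend only on $W,\omega,n,N,v$. Put $L=K_X+\Delta$ and $\alpha=L+\omega$. Let $X\to Z'\to Z=f(X)$ be the Stein factorization, with general fiber $F$. Set $d=\dim Z$ and $e=n-d$. Then
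\[
\alpha^e\omega^d=(L^e\cdot F)\cdot\deg(Z'/Z)\cdot(\omega^d\cdot Z).
\]
Each factor is at least $c$; for the first one use Theorem~\ref{thm:KSBA}(1). Since $\alpha-\frac12\omega$ is nef, we get
\begin{equation}\label{eq:mixed}
c\leq\alpha^k\omega^{n-k}\leq C\qquad\text{for }e\leq k\leq n.
\end{equation}
So the three factors are also at most $C$.

\emph{Step 1: a moduli map.} Suppose $e>0$. Take a log resolution $\widetilde X\to X$, and let $\widetilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. With $\epsilon$ as in Theorem~\ref{thm:KSBA}(2), let $(X_1,\Delta_1)$ be the log canonical model of $(\widetilde X,(1-\epsilon)\widetilde\Delta)$ over $W$. Its general fibers $F_1$ over $Z'$ have log discrepancies at least $\epsilon$ and volume at most $L^e\cdot F$. Let $u\colon U\to M$ be the family given by Theorem~\ref{thm:KSBA}(3). It does not depend on $f$, and $L_U+\lambda$ is ample on $U$.

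The graphs of the isomorphisms from the general fibers $F_1$ onto fibers of $u$ are cycles of bounded volume in $X_1\times U$. Some component of their Zariski closure in the Barlet space dominates $Z'$. Its general member is again such a graph, so it is generically finite over $Z'$, of some degree $k'\leq k$.

Let $Y\to Z$ be as in Lemma~\ref{lem:resolution}. Let $Z''$ be a K\"ahler resolution of the Galois closure of our component over $Z'$, on which the map to $Y$ and the $k'$ conjugate maps to $M$ are holomorphic. Let $U_j\to Z''$ be the corresponding pullbacks of $U$. Each $U_j$ is bimeromorphic to the main component of $X\times_{Z'}Z''$. Take a K\"ahler manifold $X''$ resolving all of these spaces, and let $L_j,\lambda_j$ be the pullbacks of $L_U,\lambda$ through $U_j$. These classes are nef, and $\deg(X''/X)\leq k!$.

The unordered tuple of the maps $X''\to U$ descends to a meromorphic map
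\[
\phi\colon X\dashrightarrow\Sym^{k'}U,
\]
which is generically finite on $F$. A fixed ample class on $\Sym^{k'}U$ pulls back to the class $h=\sum_j(L_j+\lambda_j)$ on $X''$.

\emph{Step 2: comparison with the stable model.} Suppose also $d>0$. For divisible $m$, both $mL$ and $m(L_j+K_Y)$ define invertible sheaves of meromorphic $m$-canonical forms on $X''$. So
\[
G=L-L_j-K_Y
\]
is a well-defined $\QQ$-divisor. Remove from $Z$ an analytic subset of codimension at least two, so that $Z''$ and $Y$ are finite and $X$ is equidimensional over the complement. We claim that $G$ is effective over this complement.

There, $mL_j$ is generated by sections $\eta$ defined on $U_j$ over small open sets $V\subset Z''$. Let $\theta$ be a local generator of $\omega_Y$. We must show that $\eta\otimes\theta^m$ is a section of $mL$. It is enough to check this along each prime divisor $D'$ of the normalized main part of $X\times_{Z'}V$. Such a $D'$ lies over a prime divisor $D$ of an open subset of $X$, with some ramification index $r$.

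If $D'$ dominates $V$, we can work over a general point, where the covers are \'etale. There $\eta\otimes\theta^m$ is a section of $m(K_{X_1}+\Delta_1)$, hence of $m(K_{\widetilde X}+\widetilde\Delta)$, hence of $mL$.

Otherwise $D'$ dominates a divisor of $V$. Near a general point of that divisor, $V\to Y$ has the form $t_1=x_1^a$ and $t_i=x_i$ for $i>1$, and the divisor is $\{x_1=0\}$. Up to a unit,
\[
\theta=t_1\cdot\frac{dx_1}{x_1}\wedge dx_2\wedge\dots\wedge dx_d .
\]
The pair $(U_j,\Delta_{U_j}+\dv x_1)$ is lc by Lemma~\ref{lem:locstable}(1), so $t_1^{-m}\eta\otimes\theta^m$ is logarithmic. Also, $t_1$ is a holomorphic function on an open subset of $X$ that vanishes along $D$. Thus
\[
\lord_{D'}(\eta\otimes\theta^m)\geq m\ord_{D'}t_1\geq mr\geq mrA_{X,\Delta}(D).
\]
The last number is the log order of a generator of $mL$. This proves the claim.

\emph{Step 3: the degree of $\phi$.} We show that
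\begin{equation}\label{eq:degree}
h\cdot\alpha^{n-1}\leq C.
\end{equation}
If $d=0$, this is clear, because $\lambda_j=0$ and $L_j\leq L$.

Let $d>0$. The class $\omega^{d-1}$ vanishes on the negative part of $G$, so $G\cdot\alpha^e\omega^{d-1}\geq0$. The number $K_Y\cdot\alpha^e\omega^{d-1}$ equals $(L^e\cdot F)\deg(Z''/Z)(K_Y\cdot\omega^{d-1})$, which is bounded. With~\eqref{eq:mixed} this gives
\[
L_j\cdot\alpha^e\omega^{d-1}\leq C.
\]
Now~\eqref{eq:KT}, with $\xi=L_j$, $\zeta=\alpha$ and $\Omega=\omega^{d-1}$, bounds the height $L_j^{e+1}\omega^{d-1}$. By the definition of the CM class,
\[
\lambda_j\cdot\alpha^e\omega^{d-1}=(L^e\cdot F)\,(L_j^{e+1}\omega^{d-1})\leq C.
\]
Hence $h\cdot\alpha^e\omega^{d-1}\leq C$.

On the general fiber we have $L_j\leq L$, so $L_j\cdot L^{e-1}\geq L_j^e\geq c$ there. Thus $h\cdot\alpha^{e-1}\omega^d\geq c$. Then~\eqref{eq:KT}, with $\xi=\alpha$, $\zeta=\omega$ and $\Omega=h\alpha^{e-1}$, gives~\eqref{eq:degree}.

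\emph{Step 4: the branch locus.} Put $W'=W\times\Sym^{k'}U$, $\Phi=(f,\phi)$ and $\beta=\omega+h$. If $e=0$, put $W'=W$, $\Phi=f$ and $\beta=\omega$. In both cases, $\Phi$ is generically finite onto its image $X^\flat$, and $\beta$ comes from a fixed K\"ahler class on one of finitely many spaces $W'$. Moreover, $\beta\cdot\alpha^{n-1}\leq C$.

Let $\widetilde X$ now be any log resolution on which $\Phi$ is holomorphic. Put $\Theta=\Supp\widetilde\Delta$ and $\Gamma=\frac1{2N}\Theta$. Let $L^c$ be the log canonical class of the log canonical model of $(\widetilde X,\Gamma)$ over $W'$. By Lemma~\ref{lem:nef} applied to $W'$, the class $\gamma=L^c+s\beta$ is nef for a fixed $s>0$.

On a common resolution, $K_{\widetilde X}+\Gamma-L^c$ is effective and contracted in $W'$. Since $\alpha^{n-1}$ vanishes on divisors exceptional over $X$, we get
\[
\gamma\cdot\alpha^{n-1}\leq(K_{\widetilde X}+\Gamma+s\beta)\cdot\alpha^{n-1}\leq(L+s\beta)\cdot\alpha^{n-1}\leq C.
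\]
By~\eqref{eq:KT} and~\eqref{eq:mixed}, $(\gamma+\beta)^n\leq C$. Therefore
\[
\beta^n\leq C\qquad\text{and}\qquad(K_{\widetilde X}+\Gamma)\cdot\beta^{n-1}=L^c\cdot\beta^{n-1}\leq C.
\]
The first inequality bounds $\deg\Phi$ and the volume of $X^\flat$. Let $Y^\flat\to X^\flat$ be as in Lemma~\ref{lem:resolution}, and choose $\widetilde X$ mapping to $Y^\flat$, with ramification divisor $R=K_{\widetilde X}-K_{Y^\flat}$. The second inequality gives $(R+\Theta)\cdot\beta^{n-1}\leq C$. So the union $\Sigma\subset X^\flat$ of the divisorial images of the components of $R+\Theta$ has bounded volume.

By purity of the branch locus, the finite part of the Stein factorization of $\Phi$ is \'etale over $X^\flat_{\mathrm{reg}}\smallsetminus\Sigma$. A prime divisor meeting this \'etale cover corresponds to a divisor of $\widetilde X$ outside $\Theta$, that is, to a divisor of $X$ outside $\Supp\Delta$.

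\emph{Step 5: families of covers.} Apply Remark~\ref{rmk:induction} to the pairs of cycles $(X^\flat,\Sigma)$. We may assume that they are fibers of a family over a compact K\"ahler manifold $T$. We may also assume that, over $T^0$, the sets $X^\flat_{\mathrm{reg}}\smallsetminus\Sigma$ form the complement $\cV$ of a relative snc divisor in a smooth proper family. Then $\cV\to T^0$ is a topological fiber bundle whose fiber has finitely generated fundamental group.

After base change by $\cV\to T^0$ itself, this bundle has a section. Monodromy then permutes the finitely many subgroups of index at most $C$ in the fundamental group of the fiber. After a finite \'etale base change it fixes each of them. So every connected cover of degree at most $C$ of a fiber is induced by one of finitely many \'etale covers of $\cV$.

By the Grauert--Remmert extension theorem, all the \'etale covers used here extend to finite covers of the compactifications. Take log resolutions, with boundary the complement of the cover of $\cV$. Shrink $T^0$, and make one more finite base change so that the strata have connected fibers. The resulting log smooth families carry all our maps over a dense Zariski-open subset of the original base.
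\end{proof}

\subsection{Volumes in a log smooth family}
Fix a log smooth family $(\cZ,\cB)\to T$. A \emph{toroidal model} $(\cZ',\cB')$ is a sequence $\cZ'\to\cZ$ of blow-ups of strata, together with a boundary $\cB'$ supported on the preimage of $\cB$. There are countably many toroidal models. We say that $f$ \emph{comes from} $(\cZ',\cB')$ if it is the log canonical model over $W$ of $(Z_t',B_t')$ for some $t\in T^0$.

\begin{lemma}\label{lem:generic}
Let $T_1\subset T$ be an irreducible analytic subset. Suppose that $K_{Z_t'}+B_t'$ is big over $W$ for a Zariski-dense set of $t\in T_1\cap T^0$. Then, for general $t\in T_1$, the log canonical models of the pairs $(Z_t',B_t')$ over $W$ are the fibers of one pair projective over $W\times\widetilde T_1$, where $\widetilde T_1$ is a resolution of $T_1$. In particular, they have the same volume.
\end{lemma}
\begin{proof}
After base change and resolution we may assume $T_1=T$. By Theorem~\ref{thm:KSBA}(1), a fixed multiple of $K_{\cZ'}+\cB'$ defines a birational map on a Zariski-dense set of fibers of $\cZ'$ over its image in $W\times T$. By generic base change for this one multiple, $K_{\cZ'}+\cB'$ is big over $W\times T$. So it has a log canonical model.

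On a common resolution, the two log canonical divisors differ by an effective divisor that is exceptional over the model. The same is true on general fibers over $T$.
\end{proof}

The next proposition adapts~\cite[\S5]{HMX13} and~\cite{HMX18}. Since our coefficients lie in a finite set, concavity gives the required model in one step.

\begin{proposition}\label{prop:limit}
Let $f_i\colon(X_i,\Delta_i)\to W$ be normal stable maps carried by $(\cZ,\cB)$. After passing to a subsequence, there are a toroidal model $(\cZ',\cB')$ and a number $v_\infty$ with the following properties.
\begin{enumerate}
\item We have $\vol(f_i)\leq v_\infty$ and $\vol(f_i)\to v_\infty$.
\item If $\vol(f_i)=v_\infty$, then $f_i$ comes from $(\cZ',\cB')$.
\item If the log discrepancies of all the pairs $(X_i,\Delta_i)$ are at least some $\epsilon>0$, then $\vol(f_i)=v_\infty$ for all $i$.
\end{enumerate}
\end{proposition}
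\begin{proof}
In case (3) we take $\epsilon\leq1$ rational. Otherwise we put $\epsilon=0$. Let $t_i\in T^0$ be the point that carries $f_i$, and set $L_i=K_{X_i}+\Delta_i$ and $R_i=R(X_i/W,L_i)$.

\emph{Step 1: the model.} All the fibers $(Z_t,B_t)$ have the same cone complex. Its primitive lattice points are the \emph{toroidal divisors}, those of log discrepancy $0$ for $(Z_t,B_t)$. Every other divisor has log discrepancy at least $1$ for this pair.

Let $A_i$ be the log discrepancy function of $(X_i,\Delta_i)$ on the rational points of the complex. The elements of $R_i$ of a divisible degree $m$ are sections of $m(K_{Z_{t_i}}+B_{t_i})$. If $\mathfrak b$ is their base ideal, then $A_i=\frac1m\ord(\mathfrak b)$. So $A_i$ is non-negative, homogeneous, and concave on each cone.

For a toroidal divisor $E$, set $a_i(E)=A_i(E)$ if $E$ is a divisor on $X_i$, and $a_i(E)=\epsilon$ otherwise. Then $a_i\leq A_i$, and the $a_i$ take values in a fixed finite subset of $[\epsilon,1]$. After a diagonal argument, each sequence $a_i(E)$ is eventually constant, with value $a(E)$.

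By Dickson's lemma there is a finite set $\cE$ of toroidal divisors with the following property. For every toroidal $E$ in a cone $\sigma$, some $E'\in\cE\cap\sigma$ satisfies $E-E'\in\sigma$ and $a(E')=a(E)$. For $x\in\sigma$, define
\[
\psi(x)=\max\Big\{\sum_{E'\in\cE\cap\sigma}c_{E'}\,a(E')\ :\ c_{E'}\geq0,\quad x-\sum c_{E'}E'\in\sigma\Big\}.
\]
This is compatible with faces and defines a rational piecewise linear function. We have $\psi(E)\geq a(E)$ for all $E$. Discard finitely many $i$, so that $a_i=a$ on $\cE$. Then $\psi\leq A_i$ by concavity.

Blow up strata until $\psi$ is linear on every cone, and call the result $\cZ'$. Give each toroidal divisor $E$ on $\cZ'$ the coefficient $1-\min\{1,\psi(E)\}$ in $\cB'$. For rational $\delta\in[0,1]$, write
\[
R_i^\delta=R\big(Z'_{t_i}/W,\ K_{Z'_{t_i}}+(1-\delta)B'_{t_i}\big).
\]

\emph{Step 2: two inclusions.} Every prime divisor $D$ of $Z'_{t_i}$ has coefficient at least $1-A_{X_i,\Delta_i}(D)$ in $B'_{t_i}$. For toroidal $D$ this follows from $\psi\leq A_i$. For the others, both numbers are zero because the family carries $f_i$. Hence
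\begin{equation}\label{eq:upper}
R_i\subset R_i^0 .
\end{equation}

Conversely, any toroidal $E$ is a sum $\sum n_jE_j$ of rays of $\cZ'$ with positive integers $n_j$. So
\[
A_{Z'_t,B'_t}(E)=\sum n_j\min\{1,\psi(E_j)\}\geq\min\{1,\psi(E)\}\geq a(E).
\]
Fix $\delta>0$. Only finitely many divisors have log discrepancy less than $1$ for $(Z'_t,(1-\delta)B'_t)$. They are toroidal and do not depend on $t$, so $a_i=a$ on them for large $i$. Then every prime divisor on $X_i$ has log discrepancy for $(Z'_{t_i},(1-\delta)B'_{t_i})$ at least as large as for $(X_i,\Delta_i)$. Thus
\begin{equation}\label{eq:lower}
R_i^\delta\subset R_i\qquad\text{for }i\geq i(\delta).
\end{equation}
If $\epsilon>0$, then $(Z_t',B_t')$ is klt, and~\eqref{eq:lower} also holds for $\delta=0$.

\emph{Step 3: volumes.} Pass to a subsequence with irreducible Zariski closure $T_1$, such that every proper analytic subset of $T_1$ contains $t_i$ for only finitely many $i$. By~\eqref{eq:upper}, $K_{Z'_{t_i}}+B'_{t_i}$ is big over $W$. By Lemma~\ref{lem:generic}, we may assume that its log canonical model has a volume $v_\infty$ independent of $i$. Now Lemma~\ref{lem:compare} and~\eqref{eq:upper} give $\vol(f_i)\leq v_\infty$ and (2). The case $\delta=0$ of~\eqref{eq:lower} gives (3).

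By Theorem~\ref{thm:KSBA}(2), there is a fixed $\delta_0>0$ such that $K_{Z'_{t_i}}+(1-\delta_0)B'_{t_i}$ is also big over $W$. Let $L_i^0$ and $L_i^{\delta_0}$ be the log canonical classes of the models defined by $R_i^0$ and $R_i^{\delta_0}$. Fix a rational $\theta\in(0,1)$. The product of an element of degree $(1-\theta)m$ of $R_i^0$ and an element of degree $\theta m$ of $R_i^{\delta_0}$ lies in $R_i^{\theta\delta_0}$. So~\eqref{eq:lower} gives
\[
L_i\geq(1-\theta)L_i^0+\theta L_i^{\delta_0}
\]
on a common resolution, for large $i$. All three classes become nef after adding $\omega$, by Lemma~\ref{lem:nef}. Therefore $\vol(f_i)\geq(1-\theta)^nv_\infty$ for large $i$. Letting $\theta\to0$ completes the proof of (1).
\end{proof}

\begin{corollary}\label{cor:normal}
The volumes of normal stable maps satisfy the DCC. Those of a given volume occur as fibers of finitely many pairs projective over $W\times T$, with $T$ a compact K\"ahler manifold.
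\end{corollary}
\begin{proof}
A strictly decreasing sequence of volumes would contradict Theorem~\ref{thm:birbounded} and Proposition~\ref{prop:limit}(1).

Now fix the volume, and enumerate the toroidal models of the families of Theorem~\ref{thm:birbounded}. If for every $i$ some $f_i$ came from none of the first $i$ models, the sequence $(f_i)$ would contradict Proposition~\ref{prop:limit}(1) and (2). So finitely many models suffice. We conclude by Lemma~\ref{lem:generic} and Remark~\ref{rmk:induction}.
\end{proof}

\section{Compactness}\label{sec:proofs}

\subsection{Uniqueness of limits}

\begin{lemma}\label{lem:closed}
Let $W$ be a compact K\"ahler space, and let $\cX\to S$ and $\cX'\to S'$ be stable families. The set of $(s,s')\in S\times S'$ with isomorphic fibers is closed.
\end{lemma}
\begin{proof}
Let $(s_i,s_i')\to(s,s')$ be a sequence in this set. Near the limit fibers, $\cX$ and $\cX'$ carry K\"ahler classes that restrict to $K_X+\Delta+a\omega$ on each fiber $(X,\Delta)$, for one $a\gg0$. So the graphs of the isomorphisms have bounded volume in $\cX\times\cX'$. They lie in a compact set, so by Bishop's theorem we may assume that they converge in the Barlet space.

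In the product of $S\times S'$ with the Barlet space, take a minimal analytic germ at the limit point that contains infinitely many terms of the sequence. It is irreducible, and those terms are Zariski-dense in it. Hence its general member is the graph of an isomorphism of stable maps. Pull back both families to a disk through the limit point whose other points are general. They become isomorphic over the punctured disk by a bimeromorphic map. By Lemma~\ref{lem:locstable}(2), the central fibers are isomorphic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
(1) The volume of a stable map is the sum of the volumes of the components of its normalization, taken with the boundary $\Dbar+\Delbar$. By Corollary~\ref{cor:normal}, the summands lie in a DCC set of positive numbers. Finite sums from such a set satisfy the DCC, and each $v$ is such a sum in only finitely many ways.

(2) Fix $v$. By the last remark, the number of components of $\Xbar$ and their volumes take finitely many values. Take products of the bases in Corollary~\ref{cor:normal} and disjoint unions of the families. Then all the pairs $(\Xbar,\Dbar+\Delbar)$ are fibers of finitely many pairs $(\cXbar,\cB)$ projective over $W\times T$.

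We add the involution to the parameters. Its graph gives a cycle in $\Xbar\times\Xbar\subset\cXbar\times\cXbar$. Choose a K\"ahler class $\kappa$ on $\cXbar$ that restricts to $K_{\Xbar}+\Dbar+\Delbar+a\omega$ on these fibers. It is $\tau$-invariant on $\Dbar^\nu$, by adjunction. So the graph has volume
\[
2^{n-1}\kappa^{n-1}\cdot\Dbar\leq2^{n-1}\kappa^{n-1}\cdot(\Dbar+\Delbar),
\]
which is bounded.

We may thus apply Remark~\ref{rmk:induction} in the product of $T$ with a compact part of the Barlet space. After base change, we get a family of cycles over a compact manifold $T$, of which a Zariski-dense set are graphs of gluing involutions. Let $\cD\subset\cXbar$ be its first projection. Over a dense Zariski-open set $T^0$, the divisor $\cD$ is part of $\lfloor\cB\rfloor$, and the family of cycles is the graph of an involution of $\cD^\nu$ over $W\times T^0$ that preserves the different. Indeed, each of these properties can be checked on one sufficiently general fiber.

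Shrink $T^0$ so that $(\cXbar,\cB)$ has a simultaneous log resolution over it. Proposition~\ref{prop:gluing} then gives a stable family over $T^0$ with these normalization data, and this family is meromorphic on $T$. Consequently, every element of $\Mbar:=\Mbar_{n,N,v}(W,\omega)$ occurs in one of finitely many stable families that are meromorphic on compact manifolds.

Apply Theorem~\ref{thm:reduction} to each of them with $K=T$, and take the disjoint union. All the fibers belong to $\Mbar$. Indeed, the volume is locally constant in a stable family. Also $N\Delta$ restricts to an integral divisor on each fiber, because the total space is smooth at the general points of the restriction.

(3) Let $K$ be as in (2). By Lemma~\ref{lem:closed}, isomorphism of fibers is a closed equivalence relation $\sim$ on $K$. So $K/{\sim}$ is compact and Hausdorff, and $K/{\sim}\to\Mbar$ is a continuous bijection.

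To see that it is closed, let $Q\subset K$ be closed and let $S'\to\Mbar$ be induced by a stable family. The preimage in $S'$ of the image of $Q$ is the projection of a closed subset of $Q\times S'$, by Lemma~\ref{lem:closed}. It is closed because $Q$ is compact. Thus $K/{\sim}\to\Mbar$ is a homeomorphism.\qed

\subsection{Proof of Corollary~\ref{cor:gromov}}
By Theorem~\ref{thm:birbounded} and Proposition~\ref{prop:limit}(3), a subsequence has constant volume. By Theorem~\ref{thm:main}(2), its members are the fibers of one stable family over points of a compact set, and a further subsequence of these points converges.\qed

\end{document}
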